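\documentclass[11pt,oneside,notitlepage]{book}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ort}{\mathrm O}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\T}{\mathsf T}
\newcommand{\w}{\mathsf w}
\newcommand{\sq}{\mathsf q}
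\newcommand{\FL}{\mathcal F_{\rm Lie}}
\newcommand{\FV}{\mathcal F_{\rm vec}}
\newcommand{\rL}{\rho_{\rm Lie}}
\newcommand{\rV}{\rho_{\rm vec}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\hgt}{ht}

\title{\textbf{The fundamental lemma for the Bernstein center in the orthogonal Gan--Gross--Prasad comparison}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter
\maketitle
\begin{center}\small\bfseries Abstract\end{center}
\begin{quote}\small
Mao and Wan have constructed a comparison of relative trace formulas for $\SO(2n+1)\times\SO(2n)$ and proved its unit fundamental lemma. We show that, over every $p$-adic field, their matching of test data commutes with the whole Bernstein center of $\GL_{2n}\times\GL_{2n}$, which acts on the orthogonal side through Arthur's functorial transfer. At the places covered by their theorem we deduce a fundamental lemma for the Bernstein center at every principal congruence level.
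\end{quote}
{\let\clearpage\relax\tableofcontents}
\mainmatter

\chapter{Introduction}

\section{The orthogonal comparison}

Let $W\subset V$ be quadratic spaces of dimensions $2n$ and $2n+1$ over a number field. The Gan--Gross--Prasad conjecture \cite{GGP} relates the $\SO(W)$-periods of cusp forms on $\SO(V)\times\SO(W)$ to central $L$-values. Extending the rank one work of Krishna \cite{Kri}, Mao and Wan \cite{MW} compare the relative trace formula of these periods with one on $\GL_{2n}\times\GL_{2n}$. The latter is built from a Shalika period, two exceptional theta forms and a mirabolic Eisenstein series.

Over a $p$-adic field $F$ this gives two kinds of orbital integrals, indexed by the same regular orbits $z$. The linear one, $J_z(\tau)$, is attached to a test datum
\[\tau\in C_c^\infty(\GL_{2n}(F))\otimes\Omega\otimes\cS(F^{2n}),\]
where $\Omega$ is the tensor square of the exceptional representation. The orthogonal one, $I_z(f)$, is attached to a family $f=(f_W)_W$ of test functions on the groups $\SO(V)\times\SO(W)$. We say that $\tau$ and $f$ \emph{match} if $J_z(\tau)=I_z(f)$ for all regular $z$. The main theorem of \cite{MW} states that the unit elements match when $p$ is odd and the residue field has $q>3$ elements.

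\subsection*{Other comparisons}
For base change and endoscopy, Clozel \cite{Clo} and Hales \cite{Hal} passed from the unit element to the spherical Hecke algebra by global arguments. Ferrari \cite{Fer} treated the unit elements at principal congruence level, and Haines \cite{Hai} conjectured that endoscopic transfer commutes with the stable Bernstein center. In the Jacquet--Rallis comparison, the fundamental lemma for the spherical Hecke algebra is due to Leslie \cite{Les} and the comparison of relative characters to Beuzart-Plessis \cite{BP}. For two comparisons of Kuznetsov type, Mao and Wan \cite{MW2,MW3} obtain spherical fundamental lemmas locally, by finding the same gamma factors on both sides.

For the orthogonal comparison, \cite[\S1.4]{MW} lists the spherical Hecke algebra and the local spectral comparison among the open problems. We prove the analogue of Haines' conjecture, which concerns all Bernstein components.

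\section{Main results}

Let $\fZ$ be the Bernstein center of $\GL_{2n}(F)\times\GL_{2n}(F)$. It acts on linear test data through their first two tensor factors. Functorial transfer defines a homomorphism $b$ from $\fZ$ to the Bernstein center of each $\SO(V)\times\SO(W)$ (\S\ref{sec:center}).

\begin{theorem}\label{thm:main}
Let $F$ be any finite extension of $\mathbb Q_p$ and let $n\ge1$. If $\tau$ and $f$ match, then $\zeta\tau$ and $b(\zeta)f$ match for every $\zeta\in\fZ$.
\end{theorem}

The prime $p=2$ is allowed, and there is no condition on the quadratic spaces or on the level of the data. Taking $\tau=0$ or $f=0$, we see that $\fZ$ acts on both spaces of regular orbital integrals. Taking for $\zeta$ an idempotent, we see that matching respects the Bernstein decomposition.

Now assume the hypothesis of the theorem of Mao and Wan:
\begin{equation}\tag{U}
p\text{ is odd},\qquad q>3,\qquad\text{the additive character $\psi$ has conductor }\cO.
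\end{equation}
Let $j\ge0$. If $W$ has a selfdual lattice $L$, let $K_{W,j}\subset\SO(L)$ and $K_{V,j}\subset\SO(L\oplus\cO e)$ be the principal congruence subgroups of level $\varpi^j$, and put $f_{j,W}=\vol(K_{W,j})^{-1}\mathbf 1_{K_{V,j}\times K_{W,j}}$. Put $f_{j,W}=0$ for the other $W$. With the notation of Chapter \ref{ch:notation}, put
\[\tau_j=f_j'\otimes(\xi^\circ\otimes\xi_j)\otimes\mathbf 1_{\varpi^{2j}\cO^n\oplus\cO^n},\qquad
\xi_j=q^{-jn(2n-1)/2}\,s(m_{\varpi^{-2j}})\xi^\circ,\]
where $f'_j$ is the idempotent of the principal congruence subgroup of level $\varpi^{2j}$ in $\GL_{2n}(\cO)$.

\begin{theorem}[Fundamental lemma for the Bernstein center]\label{thm:FL}
Assume \textup{(U)}. For all $j\ge0$, all $\zeta\in\fZ$ and all regular $z$,
\[J_z(\zeta\tau_j)=I_z(b(\zeta)f_j).\]
\end{theorem}

The case $j=0$, $\zeta=1$ is the theorem of \cite{MW}, which we use. The case $j=0$ is the fundamental lemma for the spherical Hecke algebra.

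The definition of $b$ requires the local Langlands correspondence for orthogonal groups, and the proof of Theorem \ref{thm:main} uses Arthur's classification \cite{Art}. We use these results as published; see \cite{AGIKMS} for their dependence on the twisted weighted fundamental lemma. What we need from them is stated in \S\ref{sec:center}. Chapters \ref{ch:data}, \ref{ch:hecke} and \ref{ch:fourier} are independent of them.

\section{Outline of the proof}

Theorem \ref{thm:main} is proved globally in Chapter \ref{ch:global}, in the tradition of \cite{Clo,Hal,Les}. For unitary groups the split places provide both cuspidal test functions and enough Hecke operators to separate the spectrum. Here there are no such places, and both must be obtained locally. We obtain them from Theorem \ref{thm:fourier}, which says that the Fourier transform on $\so(W)$ corresponds to a Weyl element acting on the exceptional representation. It is deduced in Chapter \ref{ch:fourier} from the corresponding result of \cite{MW} for the vector variable, by an induction modelled on that of W.~Zhang \cite{Zha}.

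In Chapter \ref{ch:data} we construct cuspidal matching data as Fourier transforms of data concentrated near a large elliptic element. We also prove there the case $\zeta=1$ of Theorem \ref{thm:FL}.

Chapter \ref{ch:hecke} supplies the Hecke operators. Multiplication by the standard $L$-series turns a Hecke function into a series of test vectors on the Lie algebra. The Fourier transform of this series satisfies the same functional equation on both sides. Hence the matching Hecke functions are stable under multiplication by the coefficients of a gamma factor, and these coefficients generate the Hecke algebra. Gamma factors are used in the same spirit in \cite{MW2,MW3}.

\section{What remains to be done}

We do not address the existence of smooth transfer \cite[Conjecture 3.2.9]{MW}, and we do not assume it. Singular orbits and the constants in the comparison of relative characters are not treated. For $p=2$ and for $q=3$ Theorem \ref{thm:main} holds, but we give no explicit data matching the unit element.

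\chapter{Notation and background}\label{ch:notation}

We follow the conventions of \cite[Chapters 2 and 3]{MW}, rewritten in terms of a normalized lift that absorbs the transfer factor.

\section{Matrices and the metaplectic cover}

Let $\cO$, $\varpi$, $q$ and $(a,b)$ be the ring of integers, a uniformizer, the residual cardinality and the Hilbert symbol of $F$. For an invertible operator $C$ write $|C|=|\det C|=q^{-\deg C}$ and $C^h=h^{-1}Ch$. The groups $\GL_j(\cO)$ have volume one. Put $G=\GL_{2n}(F)$, $K=\GL_{2n}(\cO)$ and, in blocks of size $n$,
\[u(X)=\sm1X01,\quad \bar u(X)=\sm10X1,\quad d_h=\sm h00h,\quad m_a=\sm a001,\quad m'_a=d_a^{-1}m_a,\quad \w=\sm01{-1}0.\]
In $\GL_n(F)$ put $D_a=\diag(a,1,\dots,1)$, and define $c_n$ by $c_ne_i=e_{i+1}$ for $i<n$ and $c_ne_n=(-1)^{n-1}e_1$. \emph{Hessenberg} means upper Hessenberg with all subdiagonal entries $1$.

Let $s$ be the section of the double cover defined in \cite{BLS}. The automorphisms $\T_h\tilde C=(\det C,\det h)\,\tilde h^{-1}\tilde C\tilde h$ of the cover satisfy $\T_{hh'}=\T_{h'}\T_h$. We use the following facts, collected in \cite[\S2.2 and Lemma B.1.1]{MW}.
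\begin{enumerate}[label=(C\arabic*)]
\item Block embeddings lift to the covers, compatibly with $s$ and $\T$. Lifts of $\diag(C,1)$ and $\diag(1,C')$ have commutator $(\det C,\det C')$. Writing $m_{\tilde C}$ for the lift of $m_C$ determined by $\tilde C$, we have $m_{\tilde C}\tilde d_h=\tilde d_hm_{\T_h\tilde C}$.
\item Unipotent elements have canonical lifts, compatible with conjugation; we always use these. For upper unipotent $u,u'$ one has $s(ugu')=\tilde us(g)\tilde u'$.
\item The map $a\mapsto s(D_a)$ is a continuous homomorphism, and $s(D_ac_n)=s(D_a)s(c_n)$. If $D$ is diagonal with square entries, then $s(Dg)=s(D)s(g)$ and $s(gD)=s(g)s(D)$.
\item For scalars $a$, $\T_a\tilde C=(\det C,a)\tilde C$. If $C$ is regular semisimple and $h\in F[C]^\times$, then $\T_h\tilde C=(C,h)_{F[C]}\tilde C$.
\item For odd $p$ there is a splitting $\kappa$ over $\GL_j(\cO)$. It extends the canonical lifts, and it agrees with $s$ on diagonal matrices and on $c_j$.
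\end{enumerate}

If $x$ is a cyclic vector for $S\in\GL_n(F)$, define the \emph{cyclic lift}
\[\tilde S_x=\T_h^{-1}s(S^h),\qquad h=[x,Sx,\dots,S^{n-1}x].\]

\begin{lemma}\label{lem:lift}
\textup{(a)} The lift $\tilde S_x$ is continuous in $(S,x)$, and $\T_h\tilde S_x=(\widetilde{S^h})_{h^{-1}x}$ for all $h$. One has $(\widetilde{a^2S})_x=s(a^2I_n)\tilde S_x$, and $\tilde S_{e_1}=s(S)$ for Hessenberg $S$.

\textup{(b)} Let $p$ be odd. Let $v$ be cyclic for $A$, let $r$ be a row, and suppose that $A$ and $B=A+vr-1$ are invertible. With $S=BA^{-1}$ one has $\tilde B_v=\tilde S_v\tilde A_v$.
\end{lemma}
The proof is in \S\ref{sec:lift}.

\section{The exceptional representation}

Let $\theta=\theta_{2n}$ be the untwisted exceptional representation. By \cite[Theorem 3.1]{Kap} there are nonzero functionals $\ell^\pm$, unique up to scalars, with $\ell^\pm\circ u(X)=\psi(\pm\tr X)\ell^\pm$. Lifts of the $d_h$ act on them by characters $\beta^\pm$. Here $\beta^\pm(s(d_h))$ is a Weil factor of $\det h$, and $\beta^+\beta^-=1$. Put
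\[\cB^\pm_\xi(\tilde C)=|C|^{-(2n-1)/4}\ell^\pm(m_{\tilde C}\xi).\]
Applying $u(X)$ to $\xi$ multiplies this function by $\psi(\pm\tr CX)$. In particular its support is bounded in $\Mat_n(F)$. Under (U), $\xi^\circ$ is the $\kappa(K)$-fixed vector and $\ell^\pm(\xi^\circ)=1$, so that $\ell^-=\ell^+\circ\kappa(m_{-1})$.

The group $G$ acts on $\Omega=\theta\otimes\theta$, and on $\cS=\cS(F^{1\times2n})$ by $g\Phi=|g|^{1/2}\Phi(\cdot\,g)$. We identify $\Phi$ with $\phi(v,r)=\int\Phi(r,y)\psi(-yv)\,dy$, a function of a column $v$ and a row $r$. Then
\[(d_hm_a\phi)(v,r)=|a|^{1/2}\phi(h^{-1}v,rha),\qquad(u(X)\phi)(v,r)=\psi(rXv)\phi(v,r),\]
and $\w$ acts by the Fourier transform with kernel $\psi(rv'+r'v)$. Under (U) put $\omega^\circ=\xi^\circ\otimes\xi^\circ$ and $\phi^\circ=\mathbf 1_{\cO^n\oplus\cO^{1\times n}}$.

\section{Orbital integrals}

A triple $z=(A,v,r)$ is \emph{regular} if $A$, $B=A+vr-1$ and $(rA^{i+j}v)_{0\le i,j<n}$ are invertible. The coefficients of the characteristic polynomial of $A$ and the numbers $rA^iv$, $i<n$, identify the set of regular $\GL_n(F)$-orbits with an open subset of $F^{2n}$. We call them the invariants of $z$. Define a functional on $\Omega\otimes\cS$ by
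\begin{equation}\label{eq:Lambda}
\Lambda_z(\xi^+\otimes\xi^-\otimes\phi)=\int_{\GL_n(F)}\cB^+_{\xi^+}(\T_h\tilde A_v)\,\cB^-_{\xi^-}(\T_h\tilde B_v)\,\phi(h^{-1}v,rh)\,dh.
\end{equation}
It satisfies $\Lambda_z\circ d_hu(X)=\psi(\tr X)\Lambda_z$. For $\tau=f'\otimes\omega\otimes\phi$ put
\[\Psi_\tau=\int_Gf'(g^{-1})\,g(\omega\otimes\phi)\,dg,\qquad J_z(\tau)=\Lambda_z(\Psi_\tau).\]
This is the normalized integral of \cite[\S3.2]{MW}, because $A$ and $B$ are both Hessenberg in the basis $A^iv$. The group $G\times G$ acts on test data by right translation on $f'$ and by its action on $\omega$. The map $\tau\mapsto\Psi_\tau$ is equivariant for the first factor.

Let $W$ run over the quadratic spaces of dimension $2n$, and put $V=W\oplus Fe$ with $(e,e)=1$. By \cite[Proposition 3.2.2]{MW}, an explicit map $z\mapsto(W_z,g_z)$ identifies the regular orbits with the isometry classes of pairs $(W,g)$, where $g\in\SO(V)$ and $e$ is cyclic for $g$. With $\mathsf A=\frac14(g_z+g_z^{-1}+2)$, the formula for $g_z$ gives
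\[\det(\lambda-\mathsf A)=(\lambda-1)\det(\lambda-A)^2,\qquad(e,(1-\mathsf A)\mathsf A^ie)=rA^iv.\]
So the invariants are bounded on compact subsets of $\SO(V)$, and $(e,g_ze)=1-2rv$. For a family $f_W\in C_c^\infty(\SO(V)\times\SO(W))$ put
\[f^\flat_W(g)=\int_{\SO(W)}f_W(gh,h)\,dh,\qquad I_z(f)=\int_{\Ort(W_z)}f^\flat_{W_z}(h^{-1}g_zh)\,dh.\]
Every function in $C_c^\infty(\SO(V))$ is of the form $f_W^\flat$. Under (U), the groups $\Ort(L)$ and $\SO(L)$ of a selfdual lattice have volume one.

Both $J_z(\tau)$ and $I_z(f)$ are locally constant in $z$, and they vanish unless the invariants lie in a bounded set. Indeed, the integrand of \eqref{eq:Lambda} is locally constant by Lemma \ref{lem:lift}, and the frames $(A^iv)$ and $(rA^i)$ confine $h$ to a compact set, locally uniformly in $z$. On the other side, the regular part of $\SO(V)$ is a principal $\Ort(W)$-bundle over an open set of orbits.

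\section{The Bernstein center}\label{sec:center}

For an irreducible representation $\Pi$ of a general linear group, let $\cs(\Pi)$ be its cuspidal support, viewed as a semisimple representation of the Weil group. An element of the Bernstein center is a regular function of the cuspidal support.

Let $U$ be a quadratic space of dimension $2n$ or $2n+1$. An irreducible representation $\pi$ of $\SO(U)$ or $\Ort(U)$ has a selfdual Langlands parameter of dimension $2n$ \cite{Art,CZ1,Ish}. Let $\cs(\pi)$ be the cuspidal support of the corresponding representation of $G$. We use the same notation for symplectic and metaplectic groups. If $\pi$ is a subquotient of the representation induced from $\Pi_1\otimes\dots\otimes\Pi_l\otimes\pi_0$, then
\[\cs(\pi)=\cs(\pi_0)\oplus\bigoplus_i\bigl(\cs(\Pi_i)\oplus\cs(\Pi_i)^\vee\bigr);\]
see \cite{Moe,Mou,AMS}. Hence, for $\zeta\in\fZ$, the function $\pi\boxtimes\sigma\mapsto\zeta(\cs\pi,\cs\sigma)$ is regular on the Bernstein variety of $\SO(V)\times\SO(W)$. This defines $b(\zeta)$. On unramified representations, $\cs$ is given by the standard representation of the $L$-group.

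\begin{proposition}\label{prop:rigid}
Let $U,U'$ be anisotropic quadratic spaces over a number field, with the same dimension $2n$ or $2n+1$ and the same discriminant. Let $\pi$ be an irreducible automorphic representation of $\Ort(U)(\A)$. Let $\pi'$ be one of $\Ort(U')(\A)$, or a cuspidal representation of $\GL_{2n}(\A)$. If $\cs(\pi_\fp)=\cs(\pi'_\fp)$ at almost all places $\fp$, then this holds at all finite places.
\end{proposition}
\begin{proof}
We pass to a split group by theta lifting, as in \cite{GI,CZ2}, using three known results.
\begin{enumerate}[label=(\roman*)]
\item Far enough in the stable range, the tensor product of the local theta lifts of a discrete automorphic representation occurs in the discrete spectrum \cite{Li}.
\item Such a local lift changes $\cs$ into $(\cs\otimes\chi)\oplus\mu$, where the quadratic character $\chi$ and the sum of characters $\mu$ depend only on the dimensions and the discriminant. For supercuspidal representations this is contained in \cite{AG}. The general case follows from the description of the cuspidal support of a theta lift in \cite{Kud}.
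\item A discrete automorphic representation of a split symplectic or odd special orthogonal group has, at every finite place, the same $\cs$ as an isobaric representation of a general linear group. Indeed, its local components lie in the packets of a global Arthur parameter \cite[Theorem 1.5.2]{Art}, and on a local packet $\cs$ is the one prescribed by the parameter \cite[\S4]{Moe}.
\end{enumerate}
If $\dim U$ is even, lift $\pi$ to a symplectic group. If it is odd, lift $\pi$ to a metaplectic group and then to a split odd orthogonal group. After a quadratic twist we obtain an isobaric representation whose local cuspidal supports are $\cs(\pi_\fp)\oplus\mu_\fp$, for a fixed sum $\mu$ of Hecke characters. The same is true of $\pi'$. These two isobaric representations agree almost everywhere, so they are equal by \cite{JS}. Now cancel $\mu_\fp$.
\end{proof}

\chapter{The Lie models and some matching data}\label{ch:data}

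In this chapter we state the Fourier compatibility theorem and construct three kinds of matching data: of congruence level, cuspidal, and localized at a regular orbit.

\section{Fourier compatibility}\label{sec:models}

Assume (U). Let $\cA_m$ be the set of isometry classes of triples $(W,C,w)$, where $\dim W=m$, $C\in\so(W)$, and $w$ is cyclic for $C$. A class is determined by its moments $\mu_i=(w,C^{2i}w)$. Write $\nu=\mu_0$. Orthogonal test vectors are families $\varphi_W\in\cS(\so(W)\oplus W)$, and $R(\varphi)$ denotes the function on $\cA_m$ given by their $\Ort(W)$-orbital integrals.

Put $E=F^n=Fe_1\oplus E_0$. By \cite[Lemma 5.1.1]{MW}, $\cA_m$ is also a set of linear orbits.
\begin{itemize}
\item For $m=2n$, these are the $\GL(E)$-orbits of triples $(S,x,r)$ with $S$ and $(rS^{i+j}x)_{i,j<n}$ invertible. Here $\mu_i=rS^ix$ and $\det(\lambda-C)=\det(\lambda^2-S)$. The test space is $\theta_{2n}\otimes\cS$, and
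\[R(\xi\otimes\phi)(S,x,r)=\int_{\GL(E)}\cB^+_\xi(\T_h\tilde S_x)\,\phi(h^{-1}x,rh)\,dh.\]
\item For $m=2n-1$, they are the $\GL(E_0)$-orbits of invertible matrices $S=\sm dcb{S_0}$ with $(cS_0^{i+j}b)_{i,j<n-1}$ invertible. Here $\mu_0=d$ and $\mu_{i+1}=cS_0^ib$. The test space is $\theta_{2n}$, and $R(\xi)(S)=\int_{\GL(E_0)}\cB^+_\xi(\T_h\tilde S_{e_1})\,dh$.
\end{itemize}
In the odd model of \cite{MW} we have moved the distinguished basis vector to the first position and changed the sign of the quadratic form. All these orbital integrals are locally constant, for the same reasons as on the groups. Two test vectors \emph{match} if they have the same image under $R$.

For $E'=E$, $E_0$ or $Fe_1$, let $\iota_{E'}$ be the homomorphism from $\Mp_2(F)$ to the cover of $G$ that lifts the natural action of $\mathrm{SL}_2(F)$ on $E'\oplus E'$. Thus $\iota_E(g)=\iota_{E_0}(g)\iota_{Fe_1}(g)$. Each test space carries two actions of $\Mp_2(F)$. In the following table $\mathrm{Weil}(Q)$ denotes the Weil representation in which $\sm1t01$ acts by $\psi(tQ)$.
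\[\begin{array}{c|ccc}
&\text{orthogonal}&\text{even linear}&\text{odd linear}\\\hline
\rV&\mathrm{Weil}((w,w))&1\otimes\mathrm{Weil}(rx)&\iota_{Fe_1}\\
\rL&\mathrm{Weil}(\frac12\tr C^2)&\iota_E\otimes1&\iota_{E_0}
\end{array}\]

\begin{theorem}[Fourier compatibility]\label{thm:fourier}
Both $\rV$ and $\rL$ preserve matching.
\end{theorem}

For $\rV$ this is \cite[Theorem 5.2.1(4)]{MW} on a dense open subset of $\cA_m$, and it extends to $\cA_m$ by local constancy. The assertion for $\rL$ is proved in Chapter \ref{ch:fourier}.

The theorem holds equally for $(\psi^{-1},\cB^-)$. \emph{From here to the end of Chapter \ref{ch:hecke} we take $m=2n$ and use this version.} Let $\tilde w_0$ be the product of the canonical lifts of $\sm1101$, $\sm10{-1}1$ and $\sm1101$. Put $\FL=\rL(\tilde w_0)$ and $\FV=\rV(\tilde w_0)^{-1}$. On $\theta\otimes\cS$ these operators are $\kappa(\w)\otimes1$ and $1\otimes\w$. If $W$ has a selfdual lattice, the Weil indices are $1$, and they are the ordinary Fourier transforms in $C$ and in $w$. The signs in their kernels do not affect orbital integrals, since the four pairs $(\pm C,\pm w)$ have the same moments.

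\section{Congruence level and cuspidal data}

Identify $\so(V)$ with $\so(W)\oplus W$ by letting $X=(C,w)$ act as $y+ae\mapsto Cy+aw-(w,y)e$. By \cite[Proposition 3.2.2]{MW}, the Cayley transform $X=(g_z-1)(g_z+1)^{-1}$ satisfies $\det(1-X)=\det A^{-1}$, and its class in $\cA_{2n}$ is
\begin{equation}\label{eq:cayley}
p_z=(S,v,rA^{-1}),\qquad S=BA^{-1}.
\end{equation}
The points $p_z$ fill the dense open set where $\det(1-X)\ne0$.

\begin{lemma}\label{lem:small}
Let $c\ge1$ and $K'=1+\varpi^c\Mat_n(\cO)$. Suppose that $\xi^+,\xi^-,\phi$ are fixed by $\kappa(m_a)$ for $a\in K'$, that $\ell^+(\xi^+)=1$, and that $\cB^-_{\xi^-}(\tilde Y)\phi(x,r)=0$ unless $Y,xr\in\varpi^c\Mat_n(\cO)$. Then
\[\Lambda_z(\xi^+\otimes\xi^-\otimes\phi)=R(\xi^-\otimes\phi)(p_z),\]
and both sides vanish unless $\det A$ is a unit.
\end{lemma}
\begin{proof}
By equivariance it suffices to compare the integrands at $h=1$. By Lemma \ref{lem:lift}(b) they are
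\[\cB^+_{\xi^+}(\tilde A_v)\cB^-_{\xi^-}(\tilde S_v\tilde A_v)\phi(v,r)\qquad\text{and}\qquad\cB^-_{\xi^-}(\tilde S_v)\phi(v,rA^{-1}).\]
Since $A=1+B-vr$ and $A^{-1}=1-S+vrA^{-1}$, both vanish unless $A\in K'$. In that case $\tilde A_v=\pm\kappa(A)$. The sign occurs twice in the first expression, so the two are equal.
\end{proof}

\begin{proposition}\label{prop:level}
Under \textup{(U)}, $\tau_j$ and $f_j$ match for all $j\ge0$.
\end{proposition}
\begin{proof}
The case $j=0$ is \cite[Theorem 3.2.8]{MW}. Let $j\ge1$. The support of $f_j'$ is a pro-$p$ subgroup of $K\cap m_{\varpi^{-2j}}Km_{\varpi^{2j}}$, over which the cover splits uniquely. Hence $\Psi_{\tau_j}=\xi^\circ\otimes\xi_j\otimes\phi_j$, where $\phi_j(v,r)=\phi^\circ(v,\varpi^{-2j}r)$. Lemmas \ref{lem:small} and \ref{lem:lift}(a) give
\[J_z(\tau_j)=R(\xi^\circ\otimes\phi^\circ)(\varpi^{-2j}S,\,v,\,\varpi^{-2j}rA^{-1}).\]
This triple has the moments of $(\varpi^{-j}C,\varpi^{-j}w)$. By the Lie algebra fundamental lemma \cite[Theorem 5.4.1]{MW}, the right side counts the selfdual lattices $L\subset W_z$ with $CL\subset\varpi^jL$ and $w\in\varpi^jL$. These conditions say that $g_z\equiv1$ modulo $\varpi^j$ on $L\oplus\cO e$. Since $f_{j,W}^\flat=\mathbf 1_{K_{V,j}}$, the count is $I_z(f_j)$.
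\end{proof}

Thus Theorem \ref{thm:FL} follows from Theorem \ref{thm:main}.

Call a vector in a smooth representation of $G$ \emph{cuspidal} if its image vanishes in the Jacquet module of every proper parabolic subgroup, standard or not. Translates of cuspidal vectors are cuspidal.

\begin{proposition}[Cuspidal data]\label{prop:cusp}
Under \textup{(U)} there are matching data $\tau=f'\otimes\omega\otimes\phi$ and $f$, with orbital integrals not identically zero, such that $\omega$ and $\Psi_\tau=\omega\otimes\phi$ are both cuspidal.
\end{proposition}
\begin{proof}
Choose $Y\in\GL_n(\cO)$ such that $\det(\lambda^2-Y)$ is irreducible modulo $\varpi$; a lift of a generator of $\mathbb F_{q^n}^\times$ will do. For nonzero $x_0,r_0$ the triple $(Y,x_0,r_0)$ is regular. Averaging over a large compact group of elements $u(X)$ against a character produces vectors $\xi^+,\xi_0$ such that
\[u(X)\xi^+=\psi(\tr X)\xi^+,\qquad u(X)\xi_0=\psi(-\tr YX)\xi_0\qquad(X\in\varpi^{-1}\Mat_n(\cO)).\]
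We can arrange that $\ell^+(\xi^+)=1$, and choose $\phi_0$ so that $\cB^-_{\xi_0}(\tilde S_x)\phi_0(x,r)$ is the indicator of a small regular neighbourhood of $(Y,x_0,r_0)$. For a large even integer $j$, and with lifts given by $s$, put
\[\xi^-=m_{\varpi^{-2j}}\kappa(\w)\xi_0,\qquad\phi=m_{\varpi^{-j}}\phi_0,\qquad\omega=\xi^+\otimes\xi^-.\]
Let $f'$ be the idempotent of a compact open subgroup fixing $\omega\otimes\phi$.

\emph{Matching.} The vector $\FL^{-1}(\xi^-\otimes\phi)$ is a nonzero multiple of $m_{\varpi^{2j}}\xi_0\otimes\phi$. Its orbital integral is a nonzero element of $C_c^\infty(\cA_{2n})$, and every such function is an orthogonal orbital integral. By Theorem \ref{thm:fourier}, $\xi^-\otimes\phi$ matches some family $\varphi$, and it does not match $0$. Lemma \ref{lem:small} applies for large $j$, since the supports shrink with $j$ while the stabilizers in $\{m_a\}$ do not change. Let $f^\flat_W$ be the Cayley transform of the restriction of $\varphi_W$ to $\{\det(1-X)\in\cO^\times\}$. Then $f$ matches $\tau$, and the orbital integrals are not all zero.

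\emph{Cuspidality.} Consider the translate
\[m_{\varpi^j}(\omega\otimes\phi)=m_{\varpi^j}\xi^+\otimes m_{\varpi^{-j}}\kappa(\w)\xi_0\otimes\phi_0.\]
Let $X\in\varpi^{j-1}\Mat_n(\cO)$. For large $j$, the element $u(X)$ multiplies the first factor by $\psi(\varpi^{-j}\tr X)$ and fixes the others. Likewise $\bar u(X)$ multiplies the second factor by $\psi(\varpi^{-j}\tr YX)$ and fixes the others. The block diagonal elements of $K''=1+\varpi^{j-1}\Mat_{2n}(\cO)$ fix all three. So $K''$ acts on $m_{\varpi^j}\omega$ and on $m_{\varpi^j}(\omega\otimes\phi)$ by the character
\[g\longmapsto\psi\bigl(\varpi^{-j}\tr\sm0Y10(g-1)\bigr),\]
which is very cuspidal in the sense of Carayol \cite{Car}. Indeed, $\sm0Y10$ has irreducible characteristic polynomial modulo $\varpi$, so its reduction lies in no proper parabolic subalgebra. The character is therefore nontrivial on the intersection of $K''$ with the unipotent radical of any proper parabolic subgroup. Hence both vectors are cuspidal.
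\end{proof}

\section{Localized data}

In the next lemma $F$ is any $p$-adic field or $\mathbb R$. Over $\mathbb R$ we use smooth vectors and the Shalika functionals of \cite{KM}, and we take the Dirac measure for $f'$.

\begin{lemma}\label{lem:bump}
Let $z_*=(A_*,v_*,r_*)$ be regular. There are matching data $\tau$ and $f$ whose orbital integrals are nonzero at $z_*$ and are supported in an arbitrarily small neighbourhood of its orbit. Moreover $f_W=0$ for $W\not\simeq W_{z_*}$, and $f_W(g_1,g_2)=0$ unless $g_1g_2^{-1}$ is regular.
\end{lemma}
\begin{proof}
Start with vectors whose functions $\cB^\pm$ do not vanish over $A_*$ and $B_*$ respectively. Convolve them along $u(X)$ with Schwartz functions whose Fourier transforms, for the kernels $\psi(\pm\tr CX)$, are supported near $A_*$ and $B_*$. This multiplies $\cB^\pm$ by those Fourier transforms. With $\phi$ supported near $(v_*,r_*)$, we can thus make $\cB^+_{\xi^+}(\tilde A_v)\cB^-_{\xi^-}(\tilde B_v)\phi(v,r)$ a nonnegative bump function at $z_*$. Choose $f'$ fixing $\xi^+\otimes\xi^-\otimes\phi$. Then $J_z(\tau)$ is a smooth function of small compact support on the set of orbits. It is the orbital integral of a function $f^\flat_W$ with regular support, since the orbit map is a principal bundle. Take $f_W(g_1,g_2)=f_W^\flat(g_1g_2^{-1})\chi(g_2)$, where $\chi$ is a test function of integral one.
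\end{proof}

\chapter{The main theorem from two Hecke identities}\label{ch:global}

We prove Theorem \ref{thm:main} assuming Proposition \ref{prop:hecke} below, which is established in Chapter \ref{ch:hecke}.

\section{The Hecke identities}

Assume (U), and let $\cH$ be the spherical Hecke algebra of $G$. If $W$ has a selfdual lattice, let $b_V$ and $b_W$ be the homomorphisms from $\cH$ to the spherical Hecke algebras of $\SO(V)$ and $\SO(W)$ dual to the standard representations. On the other spaces $W$ the families below are zero.

\begin{proposition}\label{prop:hecke}
Let $H\in\cH$ and let $z$ be regular.
\begin{enumerate}
\item[$(V)$] $\Lambda_z(H(\omega^\circ\otimes\phi^\circ))=I_z(b_V(H)\otimes1)$.
\item[$(W)$] If $1-rv\in\cO^\times$, then $\Lambda_z(H\omega^\circ\otimes\phi^\circ)=I_z(1\otimes b_W(H))$.
\end{enumerate}
\end{proposition}

Both sides of $(W)$ vanish if $rv\notin\cO$. On the left this is due to the support of $\phi^\circ$. On the right, nonvanishing forces $e$ and $g_ze$ to lie in a common selfdual lattice.

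\section{The global argument}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: reductions.} The data $\tau$ and $f$ meet only finitely many Bernstein components. On these, $\zeta$ is a finite sum of products $\zeta_1\otimes\zeta_2$. So we may assume that $\zeta$ comes from the first factor of $G\times G$ (case $V$) or from the second (case $W$).

If $a$ is a square, replacing $\psi$ by $\psi(a\,\cdot)$ replaces $\Lambda_z$ by a constant multiple of $\Lambda_z\circ m_a$. This is absorbed by translating $f'$. We may therefore change $\psi$ by a square.

Fix a regular $z_0$ over $F$. We shall prove that $J_{z_0}(\zeta\tau)=I_{z_0}(b(\zeta)f)$.

\emph{Step 2: the global data.} Choose a totally real field $k$ with $k_{\fp_0}=F$, and a character of $k\backslash\A$ whose component at $\fp_0$ is $\psi$. Choose a place $\fp_1\ne\fp_0$ satisfying (U), and take there the data of Proposition \ref{prop:cusp}. By weak approximation there is a regular $z_*$ over $k$ such that:
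\begin{itemize}
\item at $\fp_0$, the functions $J_z(\zeta\tau)$ and $I_z(b(\zeta)f)$ take the same values at $z_*$ as at $z_0$;
\item at $\fp_1$, the orbital integral at $z_*$ is nonzero;
\item $W_{z_*}$ is totally positive definite, and $r_*v_*\ne1$.
\end{itemize}
Let $\Sigma$ be a finite set of places containing $\fp_0$, $\fp_1$, the real places and a further odd place $\fp_2$. Take it so large that, outside $\Sigma$, (U) holds, $z_*$ is integral, and $\det A_*$, $\det B_*$, the Hankel determinant and $1-r_*v_*$ are units. Outside $\Sigma$ use $\tau_0$ and $f_0$, whose orbital integrals at $z_*$ equal $1$. At $\fp_0$ use $\tau$ and $f$. At the remaining places of $\Sigma$ use Lemma \ref{lem:bump}. Call the resulting global data $\boldsymbol\tau$ and $\boldsymbol f$, and put
\[J(\boldsymbol\tau)=\sum_z\prod_\fp J_z(\tau_\fp),\qquad I(\boldsymbol f)=\sum_z\prod_\fp I_z(f_\fp).\]
Here $z$ runs over the regular rational orbits for which $\det A\det B$ lies in the square class of $\delta=\det A_*\det B_*$. Equivalently, $W_z$ has discriminant $\delta$.

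These sums are finite, because the contributing invariants are rational points of a compact subset of $\A^{2n}$. Shrinking the support at $\fp_2$, we arrange that only $z_*$ can contribute to $J(\zeta\boldsymbol\tau)$ and $I(b(\zeta)\boldsymbol f)$. It is then enough to prove that
\begin{equation}\label{eq:goal}
J(\zeta\boldsymbol\tau)=I(b(\zeta)\boldsymbol f),
\end{equation}
since the factors at $\fp\ne\fp_0$ are equal and nonzero.

Let $\cH^\Sigma=\bigotimes_{\fp\notin\Sigma}\cH_\fp$ act through the same factor of $G\times G$ as $\zeta$. In case $W$, the invariant $rv$ of an orbit contributing to $J(H\boldsymbol\tau)$ or $I(b(H)\boldsymbol f)$ lies in a compact subset of $\A$ independent of $H\in\cH^\Sigma$. After shrinking again at $\fp_2$, it must equal $r_*v_*$. In both cases Proposition \ref{prop:hecke} now gives
\begin{equation}\label{eq:global}
J(H\boldsymbol\tau)=I(b(H)\boldsymbol f)\qquad(H\in\cH^\Sigma).
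\end{equation}

\emph{Step 3: the linear spectral expansion.} Let $\eta$ be the quadratic Hecke character attached to $\delta$. For a global vector $\omega$, let $\Xi_\omega$ be the part of central character $\eta$ of the corresponding product of theta forms. Let $E_\phi$ be the mirabolic Eisenstein series attached to $\phi$ and $\eta$, at $s=\frac12$. Both constructions are equivariant, and both give functions of uniform moderate growth. Let $P_{\boldsymbol\tau}$ be the image of $\Psi_{\boldsymbol\tau}$ under $\omega\otimes\phi\mapsto\Xi_\omega E_\phi$. Up to a fixed nonzero constant,
\begin{equation}\label{eq:unfold}
J(\boldsymbol\tau)=\int_{\A^\times\GL_n(k)\backslash\GL_n(\A)}\int_{\Mat_n(k)\backslash\Mat_n(\A)}P_{\boldsymbol\tau}(u(X)d_h)\,\psi(-\tr X)\,dX\,dh.
\end{equation}
This is the unfolding of \cite[Lemmas 3.1.5, 3.1.10 and Theorem 3.1.12]{MW}, in which archimedean smoothing plays no part. Fourier expansion and Poisson summation write the inner integral as an integral, over the id\`ele classes, of a sum over rational $(A,B,v,r)$ with $A-B+vr=1$. The construction of the data at $\fp_2$ removes all nonregular terms, as in \cite[Proposition A.4.1]{MW}. The regular terms unfold to $J(\boldsymbol\tau)$. All interchanges are justified, because the unfolded expression is a finite sum of integrals over compact sets. The same formula holds for $H\boldsymbol\tau$ and $\zeta\boldsymbol\tau$.

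By the choice at $\fp_1$, the functions $P_{\boldsymbol\tau}$ and $\Xi_\omega$ are cuspidal. A cuspidal function of uniform moderate growth with a unitary central character decreases rapidly, together with its derivatives. Its expansion over cuspidal representations converges absolutely in the corresponding seminorms; see for instance \cite[\S2.9]{BPCZ}. In \eqref{eq:unfold} we expand $P_{\boldsymbol\tau}$ in case $V$, and each $\Xi_\omega$ in case $W$. This gives an absolutely convergent sum
\[J(\boldsymbol\tau)=\sum_\Pi J_\Pi(\boldsymbol\tau)\]
over unitary cuspidal representations $\Pi$ of $\GL_{2n}(\A)$. Applying $H$ or $\zeta$ multiplies $J_\Pi(\boldsymbol\tau)$ by the corresponding eigenvalue on $\Pi$.

\emph{Step 4: the orthogonal spectral expansion.} Only finitely many spaces $W$ contribute to $I(\boldsymbol f)$, and for each of them $W$ and $V$ are definite. Extend the local test functions to $\Ort(V)\times\Ort(W)$: by zero at the places of $\Sigma$, and elsewhere by bi-invariance under the stabilizers of the lattices. Integrate the automorphic kernel of the resulting function over two copies of $\Ort(W)(k)\backslash\Ort(W)(\A)$. The nonregular terms vanish because of $\fp_2$. The regular ones have trivial stabilizers, and unfold to a fixed nonzero multiple of the contribution of $W$ to $I(\boldsymbol f)$. The automorphic quotients are compact, so we obtain an absolutely convergent sum
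\[I(\boldsymbol f)=\sum_W\sum_{\pi\boxtimes\sigma}I_{\pi\boxtimes\sigma}(\boldsymbol f)\]
over the automorphic representations of $\Ort(V)\times\Ort(W)$. Applying $b(H)$ or $b(\zeta)$ multiplies each term by an eigenvalue. It is determined by the local supports $\cs(\pi_\fp)$ in case $V$, and by the $\cs(\sigma_\fp)$ in case $W$.

\emph{Step 5: comparison.} For a family $c=(c_\fp)_{\fp\notin\Sigma}$ of semisimple classes in $\GL_{2n}(\C)$, let $J_c$ and $I_c$ be the sums of the terms with Satake parameter $c$. By unitarity, all parameters that occur lie in one compact set, on which $\bar c_\fp=c_\fp^{-1}$. On this set the Satake transforms of $\cH^\Sigma$ form a unital algebra that separates points and is closed under complex conjugation. The Stone--Weierstrass theorem and \eqref{eq:global} give $J_c(\boldsymbol\tau)=I_c(\boldsymbol f)$ for every $c$.

By Proposition \ref{prop:rigid} and strong multiplicity one, all representations with parameter $c$, on either side, have the same $\cs$ at $\fp_0$. Let $\zeta_c$ be the value of $\zeta$ there. Then
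\[J_c(\zeta\boldsymbol\tau)=\zeta_cJ_c(\boldsymbol\tau)=\zeta_cI_c(\boldsymbol f)=I_c(b(\zeta)\boldsymbol f).\]
Summing over $c$ proves \eqref{eq:goal}.
\end{proof}

\chapter{The Hecke identities from Fourier compatibility}\label{ch:hecke}

This chapter proves Proposition \ref{prop:hecke}. We assume (U). All identities between formal series in $t$, and all statements that such series match, are meant coefficientwise. Put
\[\mathsf L(t)=\sum_{i\ge0}(q^{-n}t)^i\,\mathbf 1_{\{g\in\Mat_{2n}(\cO):\ \deg g=i\}}\in\cH[[t]],\]
and let $\mathsf L^\vee(t)$ be its image under $g\mapsto g^{-1}$. By Tamagawa's identity the Satake transform of $\mathsf L(t)$ is $\prod_{i=1}^{2n}(1-q^{-1/2}ts_i)^{-1}$.

\section{The orthogonal side}

Let $W$ have a selfdual lattice $L$. Let $(U,N)$ be $(W,L)$ or $(V,L\oplus\cO e)$, and put
\[\alpha=q^{-(\dim U-1)/2}t,\qquad P(\alpha)=\prod_{i=0}^{n-1}(1-q^{2i}\alpha^2).\]
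We regard $b_U(H)$ as a symmetric $\Ort(U)$-invariant kernel on the set of selfdual lattices. Let $d(N_1,N_2)$ be the length of $N_1/(N_1\cap N_2)$. The unramified computation of the doubling method (\cite{GPSR}, \cite[Proposition 3]{LR}) states that
\begin{equation}\label{eq:doubling}
b_U(\mathsf L(t))(N_1,N_2)=b_U(\mathsf L^\vee(t))(N_1,N_2)=P(\alpha)^{-1}\alpha^{d(N_1,N_2)}.
\end{equation}

Give $U\oplus U$ the hyperbolic form that pairs its two summands. For a selfdual lattice $\bN\subset U\oplus U$ and $X\in\so(U)$, define
\[q^{-\hgt_\bN(X)}=\vol\{y\in U:(y,Xy)\in\bN\},\qquad\sigma_\bN(X;t)=P(\alpha)^{-1}\alpha^{\hgt_\bN(X)},\]
where $\vol N=1$. Let $\hat\sigma_\bN$ be the Fourier transform for $\psi(\tr XY)$.

\begin{lemma}\label{lem:siegel}
The series $\sigma_\bN$ lies in $\cS(\so(U))((t))$. Let $Y\in\so(W)$ be invertible.

\textup{(a)} If $U=W$, then $\hat\sigma_\bN(Y;t)=t^{\deg Y}\hat\sigma_\bN(Y;t^{-1})$.

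\textup{(b)} If $U=V$ and $\bN$ is stable under the exchange of the two $e$-coordinates, then
\[\int_{\so(W)}\sigma_\bN((C,w);t)\,\psi(\tr CY)\,dC=|Y|^{1/2}t^{\deg Y}\hat\sigma_\bN((Y,-Yw);t^{-1}).\]
\end{lemma}
The proof is in \S\ref{sec:siegel}. For a selfdual $N'\subset U$ put $\bN(N')=\{(y,y'):y+y'\in N',\ y-y'\in N\}$. For $U=V$ this lattice satisfies the hypothesis of (b), because the reflection in $e$ preserves $N$. Set
\[\sigma^U_H=\sum_{N'}b_U(H)(N,N')\,\sigma_{\bN(N')}.\]
If $g=(1+X)(1-X)^{-1}$, the substitution $y\mapsto(1-X)y$ gives $\hgt_{\bN(N')}(X)=d(N',gN)-\deg(1-X)$. Hence, by \eqref{eq:doubling},
\begin{equation}\label{eq:sigma}
\sigma^U_H(X;t)=\alpha^{-\deg(1-X)}\,b_U(H\mathsf L(t))(N,gN).
\end{equation}

\section{The linear side}

The first lemma is a computation of the type found in \cite{FJ}.

\begin{lemma}\label{lem:L}
Let $\Psi$ be a $K$-fixed vector in a representation of $G$, and let $\lambda$ be a functional with $\lambda\circ u(X)=\psi(\tr X)\lambda$. Then
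\[\lambda(\mathsf L(t)\Psi)=\int_{\GL_n(F)}t^{\deg a}\lambda(m_a\Psi)\,da,\qquad\lambda(\mathsf L^\vee(t)\Psi)=\int_{\GL_n(F)}t^{\deg a}\lambda(m'_a\Psi)\,da.\]
\end{lemma}
\begin{proof}
Both integrands vanish unless $a$ is integral. Represent $G/K$ by elements $g=u(X)\diag(a,a')$, with $X$ taken modulo $a\Mat_n(\cO)a'^{-1}$. Such a $g$ is integral exactly when $a$, $a'$ and $Xa'$ are. The sum over $X$ contributes $|a|^{-n}$ times the mean of $\psi(\tr X)$ over $\Mat_n(\cO)a'^{-1}$. This mean vanishes unless $a'\in\GL_n(\cO)$, which gives the first formula. Similarly, $g^{-1}$ is integral exactly when $a^{-1}$, $a'^{-1}$ and $a^{-1}X$ are. Now the sum over $X$ forces $a\in\GL_n(\cO)$ and contributes $|a'|^n$. This gives the second formula.
\end{proof}

For $\Psi$ in $\Omega$ or $\Omega\otimes\cS$, let $\ell_1(\Psi)$ be the result of applying $\ell^+$ to the first tensor factor. Put
\[Z(\Psi;t)=\int_{\GL_n(F)}t^{\deg a}\ell_1(m_a\Psi)\,da,\qquad Z^\vee(\Psi;t)=\int_{\GL_n(F)}t^{\deg a}\ell_1(m'_a\Psi)\,da.\]
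Since the functions $\cB^+_\xi$ have bounded support, these are Laurent series with coefficients in $\theta$ or $\theta\otimes\cS$. Define functionals on $\Omega$ by
\[\sq_{\tilde Y}(\xi\otimes\xi')=\ell^+(\xi)\cB^-_{\xi'}(\tilde Y),\qquad\hat\sq_{\tilde Y}=\sq_{\tilde Y}\circ(1\otimes\kappa(\w)).\]
We have $\sq_{\tilde Y}\circ d_h=\sq_{\T_h\tilde Y}$. The same holds for $\hat\sq$, because $\kappa(\w)=u(1)\bar u(-1)u(1)$ commutes with the lifts of $d_h$.

\begin{lemma}\label{lem:swap}
Let $\omega$ lie in the span of $G\omega^\circ$, and put $\gamma=m_{-Y}\w$. Then $\hat\sq_{\tilde Y}(\gamma\omega)=\hat\sq_{\tilde Y}(\omega)$.
\end{lemma}
\begin{proof}
Unit scalars fix $\omega$. By (C4), both sides therefore vanish if $\deg Y$ is odd. Let $\deg Y$ be even. For a suitable lift $\tilde\gamma$,
\[\hat\sq_{\tilde Y}(\xi\otimes\xi')=|Y|^{-(2n-1)/4}\ell^+(\xi)\ell^+(\tilde\gamma\xi').\]
Since $\gamma^2=d_Y$, we get $\hat\sq_{\tilde Y}(\gamma(\xi'\otimes\xi))=\beta^+(\tilde\gamma^2)\hat\sq_{\tilde Y}(\xi\otimes\xi')$. The tensor $\omega$ is symmetric, so it remains to show that $\beta^+(\tilde\gamma^2)=1$.

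With the involution $\w'=m_{-1}\w$, we have $\tilde\gamma^2=m_{\tilde Y}\cdot\kappa(\w')m_{\tilde Y}\kappa(\w')^{-1}$. By (C1) this expression is multiplicative on the group of $Y$ of even degree. That group is generated by $\GL_n(\cO)$ and the diagonal matrices with square entries. On these, $\tilde\gamma^2$ equals $\kappa(d_Y)$ and $s(d_Y)$ respectively, and $\beta^+$ is trivial on both.
\end{proof}

\begin{lemma}\label{lem:FE}
Let $\omega=H\omega^\circ$, $\Psi=H(\omega^\circ\otimes\phi^\circ)$ and $\phi\in\cS$. For $(Y,x,r)\in\cA_{2n}$,
\begin{align*}
R\bigl(\FL(Z(\omega;t)\otimes\phi)\bigr)(Y,x,r)&=t^{\deg Y}R\bigl(\FL(Z^\vee(\omega;t^{-1})\otimes\phi)\bigr)(Y,x,r),\\
R\bigl(\FL Z(\Psi;t)\bigr)(Y,x,r)&=|Y|^{1/2}t^{\deg Y}R\bigl(\FL\FV Z(\Psi;t^{-1})\bigr)(Y,x,-rY).
\end{align*}
\end{lemma}
\begin{proof}
Since $\w'\in K$, we have $\gamma m'_a\omega=m_{Ya^{-1}}\omega$. By Lemma \ref{lem:swap},
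\[\int t^{\deg a}\hat\sq_{\tilde Y}(m_a\omega)\,da=t^{\deg Y}\int t^{-\deg a}\hat\sq_{\tilde Y}(m'_a\omega)\,da.\]
Taking orbital integrals gives the first identity.

Let $M$ be the block diagonal subgroup of $G$, and put $i(\diag(a,a'))=\deg a-\deg a'$. Let $\ev_{x,r}$ be evaluation on $\cS$. Writing $\mu=d_hm_a$, the left side of the second identity is
\[\int_Mt^{i(\mu)}(\hat\sq_{\tilde Y_x}\otimes\ev_{x,r})(\mu\Psi)\,d\mu.\]
Substitute $\mu=\gamma\mu_1\w'$, so that $i(\mu)=\deg Y-i(\mu_1)$. Then use $\w'\Psi=\Psi$, Lemma \ref{lem:swap}, and $\ev_{x,r}\circ\gamma=|Y|^{1/2}\ev_{x,-rY}\circ\w$. The result is the right side.
\end{proof}

\section{Proof of the Hecke identities}

In each of the two cases, let $\fm\subset\cH$ be the subspace of those $H$ for which the identity of Proposition \ref{prop:hecke} holds for all the stated $z$. By \cite[Theorem 3.2.8]{MW}, $1\in\fm$. Let $\chi$ be the indicator of the condition $1+\nu\in\cO^\times$. Define series of test vectors as follows.
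\[\begin{array}{c|ccc}
&Z_H&Z^\vee_H&\varphi_H\\\hline
\text{case }V&Z(H(\omega^\circ\otimes\phi^\circ))&Z(H(\omega^\circ\otimes\phi^\circ))&\sigma^V_H\\
\text{case }W&Z(H\omega^\circ)\otimes\chi\phi^\circ&Z^\vee(H\omega^\circ)\otimes\chi\phi^\circ&\sigma^W_H\otimes\chi\mathbf 1_L
\end{array}\]
The family $\varphi_H$ is zero on spaces without a selfdual lattice. Extend these definitions $\C[t^{\pm1}]$-linearly to $H\in\cH[t^{\pm1}]$.

\begin{lemma}\label{lem:dictionary}
$Z_H$ matches $\varphi_H$ if and only if $H\mathsf L\in\fm((t))$. Likewise, $Z_H^\vee$ matches $\varphi_H$ if and only if $H\mathsf L^\vee\in\fm((t))$.
\end{lemma}
\begin{proof}
With $S=BA^{-1}$, Lemma \ref{lem:lift}(b) gives
\begin{equation}\label{eq:pencil}
\Lambda_z(\omega\otimes\phi)=|A|^{\frac12-n}\int\sq_{\T_h\tilde S_v}(m_{A^h}\omega)\,\phi(h^{-1}v,rh)\,dh.
\end{equation}

\emph{Case $V$.} Put $\Psi=H(\omega^\circ\otimes\phi^\circ)$ and apply Lemma \ref{lem:L} to $\Lambda_z$. Since $\Lambda_z$ is invariant under $d_a$, the series $\mathsf L$ and $\mathsf L^\vee$ give the same result. In \eqref{eq:pencil} write $\phi(h^{-1}v,rh)=|A|^{-1/2}(m_{A^h}\phi)(h^{-1}v,rA^{-1}h)$, and then substitute $a\mapsto(A^h)^{-1}a$. This gives
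\[R(Z_H)(p_z)=\alpha^{\deg A}\Lambda_z(\mathsf L\Psi)=\alpha^{\deg A}\Lambda_z(\mathsf L^\vee\Psi).\]
By \eqref{eq:sigma}, $R(\varphi_H)(p_z)=\alpha^{\deg A}I_z(b_V(H\mathsf L)\otimes1)$. The $p_z$ are dense, so the assertion follows.

\emph{Case $W$, linear side.} Let $1-rv$ be a unit. Put
\[A'=A(1-vr)^{-1}=(1-S)^{-1},\qquad r'=(1-rv)^{-1}r=rA^{-1}(1-S)^{-1}.\]
When $\phi^\circ(h^{-1}v,rh)\ne0$, the matrix $(1-vr)^h$ lies in $\GL_n(\cO)$. So for $K$-fixed $\omega$ and $\phi=\phi^\circ$ we may replace $(A,r)$ by $(A',r')$ in \eqref{eq:pencil}.

The functional $\sq_{\tilde S}\circ m_{A'}$ transforms under $u(X)$ by $\psi(\tr(1-S)A'X)=\psi(\tr X)$. It also equals $\sq_{\tilde S}\circ m'_{A'}$. Indeed, $\T_{1-S}\tilde S=\tilde S$ for regular semisimple $S$, by (C4) and the Steinberg relation, and then for all $S$ by continuity. Apply Lemma \ref{lem:L} under the integral over $h$, and absorb $A'^h$ in the variable $a$. We obtain
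\[R(Z_H)(S,v,r')=\alpha^{\deg A}\Lambda_z(H\mathsf L\omega^\circ\otimes\phi^\circ),\]
and the same formula with $Z_H^\vee$ and $\mathsf L^\vee$.

\emph{Case $W$, orthogonal side.} Let $X=(C,w)$ be the Cayley transform of $g_z$. Put $w_1=(1-C)^{-1}w$ and $g'=(1+C)(1-C)^{-1}$. By \eqref{eq:cayley}, $(C,w_1)$ has the moments of $(S,v,r')$. In particular $1+(w_1,w_1)=(1-rv)^{-1}$ is a unit. With $s_y$ the reflection in a vector $y$, we claim that
\[g_z=s_{w_1+e}\,s_e\,g'.\]
Since $(1-X)(w_1+e)=(1+(w_1,w_1))e$, both sides send $e$ to $2(1-rv)(w_1+e)-e$. For $y\in W$, the element $s_eg'$ sends $(1-X)y$ to $(1+X)y$, which is orthogonal to $w_1+e$. The vector $e$ and the vectors $(1-X)y$ span $V$, so the claim holds.

It follows that, for selfdual $L_1,L_2\subset W$, we have $g_z(L_2\oplus\cO e)=L_1\oplus\cO e$ if and only if $w_1\in L_1$ and $g'L_2=L_1$. Hence
\[I_z(1\otimes b_W(H\mathsf L))=\sum_{L_1\ni w_1}b_W(H\mathsf L)(L_1,g'L_1)=\alpha^{-\deg A}R(\varphi_H)(C,w_1),\]
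by \eqref{eq:sigma} and $\deg(1-C)=-\deg A$. Finally, every $(C,w_1)$ with $\chi=1$ and $\det(1-C)\ne0$ arises from some $z$: take $X=(C,(1-C)w_1)$. These points are dense in the support of $\chi$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hecke}]
For $H\in\cH[t^{\pm1}]$ put $\bar H(t)=H(t^{-1})$. The maps $(Y,x,r)\mapsto(Y,x,-rY)$ and $(Y,w)\mapsto(Y,\pm Yw)$ define the same bijection of $\cA_{2n}$, namely $\mu_i\mapsto-\mu_{i+1}$. So Lemmas \ref{lem:siegel} and \ref{lem:FE} give identical functional equations for the orbital integrals on the two sides. By Theorem \ref{thm:fourier}, $Z_H$ matches $\varphi_H$ if and only if $Z^\vee_{\bar H}$ matches $\varphi_{\bar H}$. By Lemma \ref{lem:dictionary}, this says
\[H\mathsf L\in\fm((t))\iff\bar H\mathsf L^\vee\in\fm((t)).\]

Let $H_0\in\fm$. Apply this equivalence with $H=H_0\mathsf L^{-1}$, and again with $\bar H=H_0(\mathsf L^\vee)^{-1}$; both are polynomials in $t$. We find that the algebra $\mathcal R=\{H\in\cH:H\fm\subset\fm\}$ contains the coefficients of $\mathsf L^\vee(t)/\mathsf L(t^{-1})$ and of $\mathsf L(t)/\mathsf L^\vee(t^{-1})$. The Satake transform of the second series is
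\[q^{-n}t^{-2n}(s_1\cdots s_{2n})^{-1}\prod_{i=1}^{2n}\frac{1-q^{1/2}ts_i}{1-q^{-1/2}ts_i},\]
and that of the first is obtained by inverting the $s_i$. The leading terms show that $(s_1\cdots s_{2n})^{\pm1}\in\mathcal R$. The logarithm of the product is
\[\sum_{l\ge1}\frac{q^{-l/2}-q^{l/2}}l\,(s_1^l+\dots+s_{2n}^l)\,t^l,\]
so $\mathcal R$ contains all power sums. Hence $\mathcal R=\cH$. Since $1\in\fm$, we conclude that $\fm=\cH$.
\end{proof}

\chapter{Proof of the Fourier compatibility}\label{ch:fourier}

We prove the assertion of Theorem \ref{thm:fourier} about $\rL$. The main point is a descent valid for all test vectors and all nonzero values of $\nu$. For the basic vectors and unit $\nu$, such descents appear in \cite[\S5.3]{MW}. We write $\ell=\ell^+$, $\beta=\beta^+$ and $\cB=\cB^+$.

\section{Descent}

Represent a point of $\cA_m$ by the rational function $\Gamma(\lambda)=\sum_i\mu_i\lambda^{-2i-1}$. In the orthogonal, even and odd models it equals, respectively,
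\[(w,(\lambda-C)^{-1}w),\qquad\lambda\,r(\lambda^2-S)^{-1}x,\qquad\lambda^{-1}\bigl(d+c(\lambda^2-S_0)^{-1}b\bigr).\]

\begin{proposition}\label{prop:descent}
Let $m\ge2$ and $\nu\in F^\times$. The map $\Gamma'\mapsto\nu/(\lambda-\Gamma')$ is a bijection from $\cA_{m-1}$ onto $\{\mu_0=\nu\}\subset\cA_m$. On each side there is a linear map $\partial_\nu$, from the test space for $m$ to that for $m-1$, such that
\[R(\partial_\nu\varphi)(\Gamma')=R(\varphi)\Bigl(\frac\nu{\lambda-\Gamma'}\Bigr),\qquad\partial_\nu\rL(g)=\rL(g)\rV(g)\partial_\nu.\]
\end{proposition}
\begin{proof}
If $H_0\subset H$ are unimodular groups, a \emph{cutoff} is a locally constant function $\chi$ on $H$, with support proper over $H_0\backslash H$, such that $\int_{H_0}\chi(h_0h)\,dh_0=1$ for all $h$.

\emph{The orthogonal side.} Fix $w\in W$ with $(w,w)=\nu$. Let $W'=w^\perp$, with the form multiplied by $-\nu^{-1}$. Every quadratic space of dimension $m-1$ arises in this way from exactly one $W$. Let $C'$ be the compression of $C$ to $W'$, and put $w'=Cw$. Then $C\mapsto(C',w')$ identifies $\so(W)$ with $\so(W')\oplus W'$, and
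\[\tfrac12\tr C^2=\tfrac12\tr C'^2+(w',w')_{W'}.\]
The vector $w$ is cyclic for $C$ exactly when $w'$ is cyclic for $C'$. The Schur complement formula gives $\Gamma=\nu/(\lambda-\Gamma')$. This proves the first assertion.

Take a cutoff for $\Ort(W')\subset\Ort(W)$ and put
\[\partial_\nu\varphi(C',w')=\int_{\Ort(W)}\chi(h)\varphi(h^{-1}Ch,h^{-1}w)\,dh.\]
The integration is over a compact set, since the orbit of $w$ is closed. This map has the required orbital integrals. It is equivariant by the displayed identity of quadratic forms, and because $\rL$ commutes with conjugation.

\emph{The even linear side.} Put $h\cdot\xi=\beta(\tilde d_h)^{-1}\tilde d_h\xi$. This action of $\GL(E)$ commutes with $\iota_E$, and $\cB_{h\cdot\xi}=\cB_\xi\circ\T_h$. Every pair with $rx=\nu$ is conjugate to $(e_1,\nu e_1^{\mathsf t})$, whose stabilizer is $\GL(E_0)$. The functions attached to the even datum $(S,e_1,\nu e_1^{\mathsf t})$ and the odd datum $S$ are related by $\Gamma=\nu/(\lambda-\Gamma')$. With a cutoff for $\GL(E_0)\subset\GL(E)$, put
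\[\partial_\nu(\xi\otimes\phi)=\int_{\GL(E)}\chi(h)\phi(h^{-1}e_1,\nu e_1^{\mathsf t}h)\,h\cdot\xi\,dh.\]
This has the required orbital integrals, and it is equivariant because $\iota_E=\iota_{E_0}\iota_{Fe_1}$.

\emph{The odd linear side.} Odd data with corner entry $\nu$ are the matrices
\begin{equation}\label{eq:gauss}
S=\begin{pmatrix}1&0\\x&1\end{pmatrix}\begin{pmatrix}1&0\\0&T\end{pmatrix}\begin{pmatrix}1&r\\0&1\end{pmatrix}D_\nu=\begin{pmatrix}\nu&r\\\nu x&T+xr\end{pmatrix},
\end{equation}
where $(T,x,r)$ is an even datum of size $n-1$. Again $\Gamma=\nu/(\lambda-\Gamma')$. We use a Heisenberg quotient of $\theta_{2n}$, complementary to the one in \cite[\S6.3]{MW}.

For a row $X=(X_1,X_2)$ on $E_0\oplus E_0$, a column $Y\in E_0\oplus E_0$ and $a\in F$, put
\[\mathsf x(X)=1+e_1X,\qquad\mathsf y(Y,a)=1+(Y+ae_1)e_{n+1}^{\mathsf t}.\]
By \cite[Theorem 3.3]{Kap} there is a surjection $p:\theta_{2n}\to\theta_{2n-2}$ with $p\circ\mathsf y(Y,a)=\psi(a)p$ and $p\circ g=|g|^{1/2}g\circ p$ for $g$ in the cover of $\GL(E_0\oplus E_0)$. Twisting by a quadratic character of the determinant does not change $\theta_{2n-2}$. So we may identify the covers in such a way that the lifts of $m_{\diag(1,T)}$ and $m_T$ determined by $\tilde T$ correspond.

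Put $j\xi(X)=p(\mathsf x(X)\xi)$. On this function $\mathsf x$ acts by translation and $\mathsf y(Y,a)$ acts by multiplication by $\psi(a+XY)$. Also $j(g\xi)(X)=|g|^{1/2}g\,j\xi(Xg)$. By smoothness, $j\xi$ is a Schwartz function with values in $\theta_{2n-2}$.

These formulas show that the functional $\xi\mapsto\int\ell(j\xi(0,X_2))\,dX_2$ transforms by $\psi\circ\tr$ under the Shalika unipotent group. It is nonzero, since averaging over $\mathsf y$ restricts $j\xi$ to any small neighbourhood of $0$. By uniqueness we may scale $p$ so that it equals $\ell$. Define $\partial'\xi\in\theta_{2n-2}\otimes\cS$ by
\[\partial'\xi(x,r)=|\nu|^{-(2n-1)/4}\int j(m_{s(D_\nu)}\xi)(r,X_2)\,\psi(-X_2x)\,dX_2.\]
The element $\iota_{E_0}(g)$ commutes with $m_{s(D_\nu)}$, by (C1). It acts on the values of $j\xi$ by $\iota_{E_0}(g)$, and on the variable $(X_1,X_2)$ linearly. The partial Fourier transform turns this linear action into $\mathrm{Weil}(rx)$. Thus $\partial'$ has the required equivariance.

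Let $S^\natural$ be the lift of $S$ obtained from \eqref{eq:gauss} using the canonical lifts, $\tilde T_x$ and $s(D_\nu)$. If $u$ is the first factor in \eqref{eq:gauss}, then $m_u=d_u\,\mathsf y((0,-x),0)$, and $\beta$ is trivial on the canonical lift of $d_u$. The third factor gives $\mathsf x(r,0)$. The formula for $\ell$ therefore yields
\[\cB_\xi(S^\natural)=\cB_{\partial'\xi(x,r)}(\tilde T_x).\]

It remains to compare $S^\natural$ with $\tilde S_{e_1}$. Their ratio $\varepsilon=\pm1$ is invariant under $\GL(E_0)$, by (C1), (C2) and Lemma \ref{lem:lift}(a). So we may assume that $\nu x$ is the first basis vector of $E_0$ and that $T$ is a companion matrix. Write $T=D_\delta c_{n-1}u'$ with $\delta=\det T$ and $u'$ upper unipotent. Then $S$ is Hessenberg, so $\tilde S_{e_1}=s(S)$, while $\tilde T_x=(\nu,\delta)s(T)$. By (C2), $\varepsilon$ does not depend on $u'$ or $r$. Multiplying $\delta$ by $a^2$ amounts, when $u'=1$ and $r=0$, to multiplying $S$ on the right by $\diag(1,\dots,1,a^2)$. By (C3) this does not change $\varepsilon$. So for fixed $\nu$, the sign $\varepsilon$ is a function of the square class of $\det T$.

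By (C4), the action $\xi\mapsto a\cdot\xi$ of a scalar on $\theta_{2n-2}$ multiplies $\cB_\xi(\tilde T)$ by $(a,\det T)$. Hence a linear combination of these operators multiplies it by $\varepsilon$, and this combination commutes with $\iota_{E_0}$. Let $\partial_\nu$ be its composite with $\partial'$.
\end{proof}

\section{The induction}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
For $m=1$ the action $\rL$ is trivial on both sides. Let $m\ge2$, and take a matching pair. For every $\nu\ne0$ its images under $\partial_\nu$ match. By induction, and by the known assertion for $\rV$, they still match after applying $\rL(g)\rV(g)$. By Proposition \ref{prop:descent}, the $\rL(g)$-translates of the original pair have the same orbital integrals wherever $\mu_0\ne0$. This set is dense, and the integrals are locally constant.
\end{proof}

\appendix
\chapter{Technical lemmas}

\section{Cyclic lifts}\label{sec:lift}

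\begin{proof}[Proof of Lemma \ref{lem:lift}]
(a) Equivariance follows from the definition. The frames of $S$ and $a^2S$ differ by a diagonal matrix with square entries, so (C3) gives the scaling formula. If $S$ is Hessenberg, its frame at $e_1$ is upper unipotent, and $\tilde S_{e_1}=s(S)$ by (C2). Conjugating by this frame to a companion matrix shows that $S=uD_{\det S}c_nu'$. Here $u,u'$ are upper unipotent, continuous in $S$, and integral when $S$ is. Thus
\begin{equation}\label{eq:hess}
s(S)=\tilde u\,s(D_{\det S})\,s(c_n)\,\tilde u'.
\end{equation}
This proves continuity.

(b) Let $Q=\{g\in\GL_n(F):(g-1)F^n\subset Fe_1\}$. By (C1)--(C3), $s$ is a homomorphism on $Q$, and $\T_hs(g)=s(g^h)$ if $g\in Q$ and $he_1=e_1$. We record two rules. First,
\[(\widetilde{gS})_{e_1}=s(g)\tilde S_{e_1}\qquad(g\in Q).\]
Second, $\tilde k_{e_1}=\kappa(k)$ if $k\in\GL_n(\cO)$ and $e_1$ is cyclic for $k$ modulo $\varpi$. Conjugation by the cyclic frame reduces both to the Hessenberg case, where they follow from \eqref{eq:hess}.

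Since $\T_h$ is an automorphism, we may conjugate so that $v=e_1$ and the last $n-1$ rows of $A$ are those of $c_n$. Then $A=gc_n$ and $B=g'k$ with $g,g'\in Q$, where $k$ has entries $-1$ on the diagonal, $1$ on the subdiagonal and $0$ elsewhere. The two rules give $\tilde A_v=s(g)\kappa(c_n)$ and $\tilde B_v=s(g')\kappa(k)$.

The matrix $kc_n^{-1}$ differs from $1-c_n^{-1}$ only in its first row, so $e_1$ is cyclic for it modulo $\varpi$. Using both rules again, we get
\[\T_g(\tilde B_v\tilde A_v^{-1})=(\det S,\det g)\,s(g^{-1}g')\kappa(kc_n^{-1})=(\det S,\det g)\,(\widetilde{S^g})_{e_1}.\]
Since $g^{-1}e_1=(\det g)^{-1}e_1$, part (a) and (C4) show that the right side is $\T_g\tilde S_v$.
\end{proof}

\section{Siegel series of alternating forms}\label{sec:siegel}

Write $\hgt_0=\hgt_{N\oplus N}$, so that $\hgt_0(X)$ is the length of $(N+XN)/N$. Let $a^*$ denote the adjoint of $a$, and $a^{-*}$ its inverse. For $U=W$ and invertible $Y$, put $F_Y(t)=\hat\sigma_{L\oplus L}(Y;t)$. This is the normalized Siegel series of an alternating form; see \cite{HS}. We include the standard proof of its functional equation by intertwining operators (compare \cite{Ike}).

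\begin{lemma}\label{lem:F}
$F_Y$ is a polynomial, and $F_Y(t)=t^{\deg Y}F_Y(t^{-1})$.
\end{lemma}
\begin{proof}
The series $\mathsf b(Y,\alpha)=\int\alpha^{\hgt_0(X)}\psi(\tr XY)\,dX$ is constant on the compact open set $\{aYa^*:a\in\GL(L)\}$. Averaging over this set makes the integrand compactly supported. So $\mathsf b$ is a polynomial in $\alpha$, and for each $\alpha\in\C$ it represents the Fourier transform of $\alpha^{\hgt_0}$ on the set of invertible $Y$.

If $Y\in\GL(L)$, then $\mathsf b(Y,\alpha)=P(\alpha)$. Indeed, for integers $l\ge n$ we have $q^{-l\hgt_0(X)}=\int_{L^{2l}}\psi(\sum_{i=1}^l(y_i,Xy_i'))\,dy\,dy'$. Thus $\mathsf b(Y,q^{-l})$ is the density of representations of $Y$ by a unimodular alternating form of rank $2l$. By Hensel's lemma and the orders of the finite symplectic groups, this density is $\prod_{i=0}^{n-1}(1-q^{2i-2l})$.

For large real $l$, the function $q^{-l\hgt_0}$ is the restriction to the open cell of the spherical vector in a degenerate principal series of $\SO(W\oplus W)$. On this cell the standard intertwining operator is convolution with $|X|^{l-2n+1}$. It sends $q^{-l\hgt_0}$ to a positive multiple of the spherical vector $q^{(l-2n+1)\hgt_0}$. If $\alpha=q^{-l}$, this change of exponent is $t\mapsto t^{-1}$.

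The invertible $Y$ form a single $\GL(W)$-orbit. By homogeneity, the Fourier transform of $|X|^{l-2n+1}$ on this orbit is a multiple of $|Y|^{n-\frac12-l}=t^{-\deg Y}$. Hence $F_Y(t^{-1})=c(t)t^{-\deg Y}F_Y(t)$, and the case $Y\in\GL(L)$ gives $c(t)=1$. Finally, the zeros of $P(\alpha)$ lie in $|t|>1$, so the functional equation shows that $F_Y$ has no poles.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:siegel}]
By the Iwasawa decomposition, every selfdual lattice in $U\oplus U$ has the form
\begin{equation}\label{eq:iwasawa}
\{(ay,\ a^{-*}y'+X_0ay):y,y'\in N\},\qquad a\in\GL(U),\ X_0\in\so(U).
\end{equation}
Its height function is $\deg a+\hgt_0(a^*(X-X_0)a)$. This is bounded below and has compact open level sets, which proves the first assertion.

(a) A change of variables gives
\[\hat\sigma_\bN(Y;t)=\psi(\tr X_0Y)\,(q^{n-\frac12}t)^{\deg a}F_{a^{-1}Ya^{-*}}(t).\]
Now apply Lemma \ref{lem:F}.

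(b) We first compute the integral over $w$ for the standard lattice. The number $q^{\hgt_0(X)/2}$ is the largest absolute value of a sub-Pfaffian of $X$, the empty one included. Putting the alternating form of $C$ in normal form, we find $\hgt_0(C,w)=\hgt_0(C)+2i$, where $i\ge0$ is minimal with $\varpi^iw\in L+CL$. Since $\vol(L+CL)=q^{\hgt_0(C)}$,
\begin{equation}\label{eq:odd-even}
\int_W\frac{\alpha^{\hgt_0(C,w)}}{P(\alpha)}\,dw=\frac{1-\alpha^2}{1-q^{2n}\alpha^2}\,\frac{(q\alpha)^{\hgt_0(C)}}{P(\alpha)}=\frac{(q\alpha)^{\hgt_0(C)}}{P(q\alpha)}.
\end{equation}

Now fix $w$. Define $a_w(y+ce)=y+(c-(w,y))e$ for $y\in W$ and $c\in F$, and put $\bN'=(a_w^{-1},a_w^*)\bN$. Then $\hgt_\bN(X)=\hgt_{\bN'}(a_w^*Xa_w)$ and $a_w(Y,0)a_w^*=(Y,-Yw)$. Hence
\[\hat\sigma_\bN((Y,-Yw);t)=\hat\sigma_{\bN'}((Y,0);t).\]
For $X=(C,w)$, exchanging the $e$-coordinates carries $(y+ce,X(y+ce))$ to $(a_wy,a_w^{-*}(Cy+ce))$. By the hypothesis on $\bN$,
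\[q^{-\hgt_\bN(C,w)}=\vol\{(y,c)\in W\oplus F:(y,Cy+ce)\in\bN'\}.\]

Write $\bN'$ in the form \eqref{eq:iwasawa}, with $X_0=(C_0,w_0)$ and with $a$ stabilizing $W$. Let $a_1=a|_W$ and $i_1=\deg a_1$, let $i_2$ be the degree of $a$ on $V/W$, and put $Y'=a_1^{-1}Ya_1^{-*}$. Integrating first over $c$ gives
\[\hgt_\bN(C,w)=i_1-i_2+\hgt_0(a_1^*(C-C_0)a_1).\]
Since $\alpha=q^{-n}t$, the left side of (b) equals
\[\psi(\tr C_0Y)\,q^{(n-1)i_1+ni_2}\,t^{i_1-i_2}\,F_{Y'}(q^{-1/2}t).\]
On the other hand, \eqref{eq:odd-even} gives
\[\hat\sigma_{\bN'}((Y,0);t)=\psi(\tr C_0Y)\,(q^nt)^{i_1+i_2}\,F_{Y'}(q^{1/2}t).\]
Since $\deg Y'=\deg Y-2i_1$, the identity (b) follows from Lemma \ref{lem:F}.
\end{proof}

\backmatter
\end{document}
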